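# Global Rigidity of Wall Accessible Higher Rank Abelian Actions via the Geometric Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the smooth totally partially hyperbolic actions of $\mathbb Z^j\times\mathbb R^{k-j}$ on closed manifolds that remain accessible when any one pair of opposite coarse Lyapunov foliations is removed. Each is smoothly conjugate to an affine action on a compact bi-homogeneous space. No invariant measure or conformal structure is assumed, and Jordan blocks are allowed. As a consequence, the classification of accessible totally partially hyperbolic actions of higher rank semisimple groups holds without an invariant volume. The proof combines transport of jets along Lyapunov paths with a spectral gap for the group that these paths generate.

## 1. Introduction

A class of actions is globally rigid if its defining dynamical properties force its members to be algebraic. No nearby model is given, so the Lie group and the lattice must be built from the dynamics. The guiding problem is the conjecture of Katok and Spatzier that higher rank abelian Anosov actions without rank one factors are algebraic.

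Damjanović, Spatzier, Vinhage and Xu [DSVX] took up the corresponding problem for totally partially hyperbolic actions. They solved it for volume preserving actions with many accessible elements, provided that there are measurable invariant conformal structures along the leaves and measurable solutions of certain coboundary equations. When the action extends to a semisimple group, cocycle superrigidity supplies these data. An abelian action has no such source, and the conformal structures can fail to exist even in homogeneous examples. The question left open is whether accessibility alone is enough.

We prove that it is (see Theorem 3.1 for the precise statement).

**Theorem 1.1.** *A smooth totally partially hyperbolic abelian action with an accessible direction in every Weyl chamber wall is smoothly algebraic.*

Our proof shares the geometric method with the work of Vinhage and Wang on local rigidity [VW]. They transport data along paths made of coarse Lyapunov leaves, and study the group formed by these paths. The difficult pairs of foliations are the opposite ones, since no element contracts both. One observation, which underlies their central extension theorem, is that such a pair can always be bypassed, because the remaining foliations already generate the group.

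Our accessibility hypothesis resembles this observation, and we use it on a manifold where no group is available. An element of a wall is neutral along the corresponding pair of foliations and hyperbolic along all the others. Paths that bypass the pair therefore carry information about it to every point of the manifold. This gives constant exponents, then smoothness of all Hölder invariant tensors, and finally property (T) for a Levi subgroup of the path group.

### 1.1. Outline of the paper

Sections 2 and 3 contain the definitions and results, and Section 4 discusses earlier work. In Section 5 we show that the Lyapunov exponents are uniform. Section 6 contains the main technical step, a regularity theorem for invariant sections. In Section 7 we show that Lyapunov paths generate a Lie group acting on a bundle of frames. In Section 8 we show that the holonomy of Lyapunov cycles is bounded. The theorems are proved in Section 9.

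## 2. The setting

Throughout, $M$ is a closed connected manifold and $A\cong\mathbb Z^j\times\mathbb R^{k-j}$ is a closed cocompact subgroup of $\mathbb R^k$. We fix a $C^\infty$ action $\alpha$ of $A$ on $M$, write it as $x\mapsto ax$, and denote iterates by $a^n$. For $b\in\mathbb R^k$ we fix $b_n\in A$, $n\ge0$, with $b_0=0$ and $|b_n-nb|$ bounded. An estimate containing $C_\epsilon$ is asserted for every $\epsilon>0$.

### 2.1. Totally partially hyperbolic actions

An element $a$ is *partially hyperbolic with center $E^0$* if it has a dominated splitting $TM=E^s_a\oplus E^0\oplus E^u_a$, with $E^s_a\neq0$ uniformly contracted and $E^u_a\ne0$ uniformly expanded.

**Definition 2.1** ([DSVX] for $A=\mathbb R^k$). The action is *totally partially hyperbolic* if, for some $E^0$, the rays through the elements that are partially hyperbolic with center $E^0$ are dense in $\mathbb R^k$.

The following lemma is standard. We include the proof because no invariant measure is assumed.

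**Lemma 2.2.** *For such an action there are a finite set $\Delta$ of nonzero linear forms, no two positively proportional, and a continuous invariant splitting $TM=E^0\oplus\bigoplus_{\chi\in\Delta}E^{[\chi]}$ such that*
$$\|Da|_{E^{[\chi]}}\|\le C_\epsilon e^{\chi(a)+\epsilon|a|}\qquad\text{whenever }\chi(a)\le0. \tag{1}$$
*If $\Delta$ contains two independent forms, then $\|Da|_{E^0}\|\le C_\epsilon e^{\epsilon|a|}$ for all $a\in A$.*

*Proof.* Dominated splittings with given dimensions are unique, so those of the partially hyperbolic elements are $A$-invariant. A bounded invariant endomorphism preserves every dominated splitting. Hence the projections of all these splittings commute, and there is a finest common splitting.

For an invariant subbundle $E$ put
$$\omega_E(b)=\lim_{n\to\infty}\tfrac1n\log\sup_x\|Db_n|_{E_x}\|.$$
This function is subadditive and positively homogeneous, and $\|Da|_E\|\le C_\epsilon e^{\omega_E(a)+\epsilon|a|}$.

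Let $E\ne E^0$ be a summand of the common splitting. The open convex cone $\{\omega_E<0\}$ is disjoint from its negative, and their union is dense. So it is a half-space $\{\chi<0\}$. Then $\omega_E$ vanishes on $\ker\chi$ and is a positive multiple of $\chi$ on that half-space. Grouping the summands by their half-spaces and rescaling $\chi$ gives (1).

By domination and density, $\omega_{E^0}\le\omega_{E^{[\chi]}}$ on $\{\chi\ge0\}$. Thus $\omega_{E^0}\le0$ on each $\ker\chi$. Two distinct hyperplanes span $\mathbb R^k$, so subadditivity gives the last assertion. ∎

Each $E^{[\chi]}$ is a finite intersection of stable bundles. It is Hölder and tangent to the *coarse Lyapunov foliation* $W^\chi$, which has uniformly smooth leaves (see [HPS], [KaSp]). The hyperplanes $\ker\chi$ are the *walls*.

### 2.2. Lyapunov paths

A *Lyapunov path* is a finite sequence of points in which each consecutive pair, called a *leg*, lies in one leaf of some $W^{\chi'}$. The length of a leg is the distance in that leaf. A path *avoids* $\chi$ if every leg has $\chi'\notin\mathbb R\chi$.

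**Definition 2.3.** The action is *wall accessible* if

> $(*)$ for every $\chi\in\Delta$, any two points of $M$ are joined by a Lyapunov path that avoids $\chi$.

In particular $\Delta$ then contains two independent forms.

Any two points of a stable leaf are joined by a Lyapunov path inside it. Indeed, following the coarse foliations one after another defines a continuous map into the leaf with invertible derivative at the origin. Its image contains a neighborhood of the initial point, by degree theory. So for $A=\mathbb R^k$, condition $(*)$ says that a generic element of each wall is accessible.

**Example 2.4.** The genuinely higher rank translations on $G/\Gamma$ and $(G\ltimes\mathbb R^N)/(\Gamma\ltimes\mathbb Z^N)$ studied in [VW] satisfy $(*)$, by [VW, §§8–9]. They include the action on a compact quotient of $SL(4,\mathbb R)$ of the group
$$\exp\{\operatorname{diag}(t,t,s,-2t-s)+sE_{12}:\ s,t\in\mathbb R\}.$$
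Its derivative has a Jordan block on a two-dimensional Lyapunov space. By Poincaré recurrence, that space has no measurable invariant conformal structure.

## 3. Statement of main results

A diffeomorphism of $G/\Gamma$ is *affine* if it normalizes the group of left translations.

**Theorem 3.1.** *Let $\alpha$ be totally partially hyperbolic and wall accessible. Then there are a connected Lie group $G$, a cocompact lattice $\Gamma\subset G$, a compact group $K$ of affine maps acting freely on $G/\Gamma$ with $K^\circ\subset G$, and a $C^\infty$ diffeomorphism $M\cong K\backslash G/\Gamma$, such that:*

1. *every $\alpha(a)$ is induced by an affine map that normalizes $K$;*
2. *the identity component $A^\circ$ acts through a homomorphism $A^\circ\to G$ whose image commutes with $K$.*

In particular $\alpha$ preserves a smooth volume. For $A=\mathbb R^k$, it lifts to a translation action on the finite cover $K^\circ\backslash G/\Gamma$.

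**Theorem 3.2.** *Let $H$ be a connected semisimple Lie group all of whose simple factors have real rank at least two, acting smoothly on $M$. Suppose that a split Cartan subgroup acts totally partially hyperbolically, and that one of its partially hyperbolic elements with center $E^0$ is accessible. Then $M\cong K\backslash G/\Gamma$ as above, and the action is induced by a homomorphism $\widetilde H\to G$ whose image commutes with $K$.*

**Remark 3.3.** Theorem 3.2 was proved in [DSVX] for volume preserving actions. As noted there, accessibility is automatic for totally Anosov $H$-actions. Our proof does not use superrigidity.

**Remark 3.4.** We do not prove the full Katok–Spatzier conjecture. Condition $(*)$ fails for toral automorphisms, and for Weyl chamber flows of groups with rank one factors.

## 4. History of the rigidity problem

### 4.1. Local rigidity and the geometric method

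Katok and Spatzier proved local rigidity of the standard Anosov actions [KS]. Damjanović and Katok treated partially hyperbolic actions on quotients of $SL(n)$ by means of Lyapunov cycles [DK]. Vinhage and Wang extended that method to genuinely higher rank actions on symmetric and twisted symmetric space examples [VW]. In these results the ambient group is known in advance.

### 4.2. Global rigidity

On tori and nilmanifolds, Anosov actions without rank one factors were classified in [FKS] and [RW]. On arbitrary manifolds, Kalinin and Spatzier [KaSp] and then Spatzier and Vinhage [SV] treated actions with one-dimensional coarse Lyapunov foliations. Vinhage showed that the Katok–Spatzier conjecture for $\mathbb R^k$ is false if only one Anosov element is required [V].

The closest earlier result is the abelian theorem of [DSVX]. Condition $(*)$ is a version of its hypothesis of *super accessibility*. We remove its other hypotheses: the volume, the conformal structures and the solutions of coboundary equations. For higher rank lattices, Lee and Maldonado recently classified volume preserving Anosov actions, using superrigidity and an invariant connection [LM].

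### 4.3. Sources of the techniques

Building a Lie group from Lyapunov paths is the approach of [SV], and doing so on a frame bundle is that of [DSVX]. We obtain the Lie algebra from smooth invariant tensors, in the tradition of [BFL]. The idea that homogeneity spreads regularity from one point to all points comes from [RSS] and from Wilkinson [W]. Section 8 is in the spirit of Margulis's use of matrix coefficients to obstruct compact quotients [Ma].

From now until Section 9.2, $\alpha$ satisfies the hypotheses of Theorem 3.1.

## 5. Geometric preparatory step I: uniform exponents

### 5.1. Graded bundles and holonomy

An *$A$-bundle* is a Hölder vector bundle $F\to M$ with a lift of $\alpha$ by Hölder linear automorphisms, whose Hölder norms are locally bounded in $a$. We call it *graded* if it has a finite continuous invariant splitting $F=\bigoplus F^\gamma$, indexed by linear forms $\gamma$ called *weights*, with
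$$\|a|_{F^\gamma}\|\le C_\epsilon e^{\gamma(a)+\epsilon|a|}\qquad(a\in A).$$
The splitting is dominated for generic $a$, so it is Hölder. Continuous equivariant linear maps preserve weights. Sums, duals, tensor products and symmetric powers of graded bundles are graded.

**Lemma 5.1.** *If $0\to F_1\to F\to F_2\to0$ is an exact sequence of $A$-bundles and $F_1,F_2$ are graded, then $F$ is graded.*

*Proof.* For $\gamma'\ne\gamma$, consider the induced extension of $F_2^\gamma$ by $F_1^{\gamma'}$. Its continuous splittings form an affine Banach space. If $\gamma'(a)<\gamma(a)$, a large power of $a$ contracts this space. The unique fixed point is $A$-invariant.

It follows that $F$ is a sum of invariant subbundles, each an extension of some $F_2^\gamma$ by $F_1^\gamma$. On such a subbundle, divide $a$ into $O(|a|)$ bounded steps along the segment $[0,a]$. The off-diagonal part of $a$ is then a sum of $O(|a|)$ terms, each at most $C_\epsilon e^{\gamma(a)+\epsilon|a|}$. ∎

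For nearby points, let $I_{x,y}:F_x\to F_y$ be Hölder identifications that preserve the grading, with $I_{x,x}$ the identity.

**Lemma 5.2.** *Let $F$ be graded. For $y\in W^\chi(x)$ there are grading preserving isomorphisms $h_{x,y}:F_x\to F_y$, continuous on legs of bounded length, such that:*

1. *$h_{y,z}h_{x,y}=h_{x,z}$ and $h_{ax,ay}=a\,h_{x,y}\,a^{-1}$;*
2. *$h_{x,y}-I_{x,y}$ is bounded by a positive power of the length, for short legs;*
3. *$h$ commutes with tensor operations and with Hölder equivariant linear maps;*
4. *$\|h_{x,y}\|\le C_\epsilon R^\epsilon$ for legs of length at most $R$, where $R\ge1$.*

*Proof.* This is the usual construction for fiber bunched cocycles [ASV], [KaSa]. Choose $a$ with $\chi(a)<0$, and on each $F^\gamma$ put
$$h_{x,y}=\lim_{n\to\infty}a^{-n}I_{a^nx,a^ny}\,a^n. \tag{2}$$
Consecutive terms differ by at most $C_\epsilon e^{\epsilon n}d(a^nx,a^ny)^\theta$, where $\theta$ is a Hölder exponent. This gives convergence, continuity and property 2.

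For the same reason, an $a$-equivariant family of grading preserving maps vanishes if it is bounded by a power of the length. Applying this to the difference of the two sides of each identity gives 1 and 3. For 4, shorten the leg by $a^n$ with $n=O(1+\log R)$. The factors $e^{\pm n\gamma(a)}$ cancel. ∎

By 3, a Hölder invariant section is *parallel*, meaning that it is preserved by $h$. We transport along a Lyapunov path by composing the maps $h$ of its legs.

### 5.2. The tangent bundle

**Lemma 5.3.** *There is $R$ such that the paths in $(*)$ can be chosen with at most $R$ legs, each of length at most $R$.*

*Proof.* Fix $\chi$ and $x_0$. The set reached from $x_0$ by at most $n$ legs of length at most $n$, avoiding $\chi$, is compact. By Baire's theorem one of these sets has nonempty interior $O$. Every point is joined to $O$. By continuity of the foliations, all nearby points are joined to $O$ with common bounds. Compactness of $M$ finishes the proof. ∎

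**Proposition 5.4.** *The bundle $TM$ is graded. Its zero weight space is $E^0$, and $E^{[\chi]}$ is a sum of weight spaces $E^\lambda$ with $\lambda$ a positive multiple of $\chi$.*

*Proof.* Fix $\chi$, an element $a$ with $\chi(a)<0$, and $i\ge1$. Put
$$f_n(x)=\log\big\|\textstyle\bigwedge^i Da^n|_{E^{[\chi]}_x}\big\|.$$
By Hölder continuity there is $\Lambda$ such that $|f_n(x)-f_n(y)|\le1$ whenever $d(x,y)\le e^{-\Lambda n}$.

Let $(x,y)$ be a leg of length at most $R$ in $W^{\chi'}$, with $\chi'\notin\mathbb R\chi$. Choose $b\in\ker\chi$ with $\chi'(b)<0$. For some $m=O(n)$ we have $d(b_mx,b_my)\le e^{-\Lambda n}$. Since $b_m$ commutes with $a$, estimate (1) gives $|f_n\circ b_m-f_n|=o(n)$ uniformly. Hence $|f_n(x)-f_n(y)|=o(n)$, uniformly over such legs.

By Lemma 5.3, the oscillation of $f_n$ on $M$ is $o(n)$. The sequence $\max f_n$ is subadditive, so $f_n/n$ converges uniformly to a constant. Thus the singular values of $Da^n|_{E^{[\chi]}}$ are $e^{n\ell+o(n)}$, uniformly on $M$, for finitely many constants $\ell<0$.

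A uniform exponential gap between consecutive singular values implies a dominated splitting [BG, Theorem A]. So $E^{[\chi]}$ splits into subbundles on each of which a single $\ell$ occurs. These are $A$-invariant by uniqueness.

Every $a'\in A$ has the form $na+b'$, where $b'$ is within bounded distance of $\ker\chi$ and $|n|+|b'|=O(1+|a'|)$. By (1), the subbundle belonging to $\ell$ has weight $\ell\chi/\chi(a)$. Finally, $E^0$ has weight zero by Lemma 2.2. ∎

If $F$ is smooth and graded, then all its jet bundles $J^rF$ are graded. This follows from Lemma 5.1 and the exact sequences
$$0\to S^rT^*M\otimes F\to J^rF\to J^{r-1}F\to0.$$

## 6. Geometric preparatory step II: smoothness of invariant sections

The main technical step is the following.

**Theorem 6.1.** *Let $F$ be a smooth vector bundle with a smooth lift of $\alpha$, and suppose that $F$ is graded. Then every Hölder invariant section $\sigma$ of $F$ is $C^\infty$.*

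It suffices to prove that $\sigma$ has a Hölder first derivative. Its $1$-jet is then a Hölder invariant section of $J^1F$, and we can iterate.

### 6.1. Graded charts

Let $\sigma$ be $\theta$-Hölder, and fix an integer $r\ge4/\theta$. Let $V=\bigoplus V^\lambda$ and $U=\bigoplus U^\gamma$ be graded vector spaces isomorphic to the fibers of $TM$ and $F$.

A *chart* at $x$ is the $r$-jet at $0$ of a pair $c=(\phi,\Phi)$. Here $\phi:(V,0)\to(M,x)$ is a local diffeomorphism, and $\Phi(v):U\to F_{\phi(v)}$ is a smooth family of linear isomorphisms.

Let $\mathcal R$ be the algebra of polynomials on $V$, truncated above degree $r$. Grade it by giving $(V^\lambda)^*$ weight $-\lambda$. A chart is the same as an algebra isomorphism together with a compatible module isomorphism,
$$J^r_x(M,\mathbb R)\cong\mathcal R,\qquad J^r_xF\cong\mathcal R\otimes U.$$
We call it *graded* if both isomorphisms preserve weights.

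Multiplication of jets is equivariant, so it respects weights and commutes with holonomy. This has two consequences. Graded charts exist at every point, since we can lift homogeneous bases of $T_x^*M$ and $F_x$ to homogeneous jets. Also, both $A$ and the maps $h_{x,y}$ take graded charts to graded charts.

We fix a finite atlas trivializing $F$, represent charts by Taylor polynomials in it, and put
$$\sigma_c(v)=\Phi(v)^{-1}\sigma(\phi(v))\in U.$$
Another choice of representative changes $\sigma_c$ by $O(|v|^2)$.

**Lemma 6.2.** *Let $\lambda\in\mathbb R\chi$ be a weight of $TM$, possibly zero. Let $(x,y)$ be a leg in $W^{\chi'}$ with $\chi'\notin\mathbb R\chi$. Let $c$ be a graded chart at $x$, and put $c'=h_{x,y}c$. Then*
$$\sigma_{c'}(v)=\sigma_c(v)+O(|v|^2)\qquad(v\in V^\lambda).$$
*The estimate is uniform for $c$ in a compact set and legs of bounded length.*

*Proof.* Choose $b\in\ker\chi$ with $\chi'(b)<0$. Regard $\sigma$ as an invariant function $\hat\sigma$ on the total space $F^*$, linear on fibers. Fix $\xi\in(U^\gamma)^*$ and define
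$$\psi(v)=\xi\circ\Phi(v)^{-1}\in F^*_{\phi(v)}\qquad(v\in V^\lambda).$$
Then $\langle\xi,\sigma_c(v)\rangle=\hat\sigma(\psi(v))$. Define $\psi'$ from $c'$ in the same way.

The jet of $\psi$ is recorded by two linear maps into the truncated polynomials on $V^\lambda$. These are $f\mapsto f\circ\phi$ on $J^r_x(M,\mathbb R)$, and $s\mapsto\langle\psi,s\circ\phi\rangle$ on $J^r_xF$. The first kills all weights outside $\mathbb R\lambda$, and the second kills all weights outside $\gamma+\mathbb R\lambda$. Replacing $\psi$ by $b_n\circ\psi$ precomposes both maps with $b_n^{-1}$.

Let $\psi_n$ be the Taylor polynomial of degree $r$ of $b_n\circ\psi$, in coordinates of the atlas around $b_nx$. Since $\lambda(b)=0$, the preceding paragraph bounds its coefficients by
$$C_\epsilon e^{\epsilon n}\ \text{ in the base},\qquad C_\epsilon e^{(\epsilon-\gamma(b))n}\ \text{ in the fiber}. \tag{3}$$

Suppose first that $\gamma(b)\ge0$. Put $t=|v|$, $\delta=1/(r+2)$ and $N=\lceil\Lambda\log(1/t)\rceil$, where $\Lambda$ is a large constant. Choose $\epsilon$ with $\epsilon\Lambda\le\delta$. For $n\le N$, all the coefficients in (3) are then $O(t^{-\delta})$.

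Let $e_n=b_{n+1}-b_n$, which ranges over a bounded subset of $A$. The maps $e_n\circ\psi_n$ and $\psi_{n+1}$ have the same $r$-jet. Their derivatives of order $r+1$ on the ball of radius $t$ are $O(t^{-(r+2)\delta})=O(t^{-1})$. So their values at $v$ differ by $O(t^r)$. Since $\hat\sigma$ is invariant,
$$|\hat\sigma(\psi_{n+1}(v))-\hat\sigma(\psi_n(v))|=O(t^{r\theta-\delta})=O(t^3).$$
Summing over $n<N$ gives
$$\hat\sigma(\psi(v))=\hat\sigma(\psi_N(v))+O(t^2), \tag{4}$$
and the same holds for $\psi'$.

If $\gamma(b)>0$ and $\Lambda$ is large, then (3) and (4) show that both $\hat\sigma(\psi(v))$ and $\hat\sigma(\psi'(v))$ are $O(t^2)$. If $\gamma(b)<0$, the same argument with $-b$ gives the same conclusion.

Finally let $\gamma(b)=0$. The chart $b_Nc'$ is the transport of $b_Nc$ along the leg $(b_Nx,b_Ny)$, which is exponentially short. By Lemma 5.2, transport along this leg in the two jet bundles is $O(e^{-\kappa N})$-close to the identity in the atlas. Here $\kappa>0$ does not depend on $\Lambda$. Thus $\psi_N(v)$ and $\psi'_N(v)$ differ by $O(t^{-\delta}e^{-\kappa N})$. The values of $\hat\sigma$ at these points differ by $O(t^{-2\delta}e^{-\kappa\theta N})$, which is $O(t^2)$ for large $\Lambda$. Now apply (4). ∎

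### 6.2. A first order expansion

Fix a weight $\lambda$ of $TM$, a form $\chi\in\Delta$ with $\lambda\in\mathbb R\chi$, and a graded chart $c_0$. Let $\mathcal C$ be the set of transports of $c_0$ along paths that avoid $\chi$ and obey the bounds of Lemma 5.3. This set is compact and projects onto $M$. By Lemma 6.2,
$$\sigma_c(v)=\sigma_{c_0}(v)+O(|v|^2)\qquad(v\in V^\lambda), \tag{5}$$
uniformly in $c\in\mathcal C$.

**Lemma 6.3.** *There is a linear map $D:V^\lambda\to U$ such that $f(v):=\sigma_{c_0}(v)-\sigma_{c_0}(0)=Dv+O(|v|^2)$ on $V^\lambda$.*

*Proof.* Choose $\xi_0,\dots,\xi_d\in U^*$, where $d=\dim U$, whose convex hull contains $0$ in its interior.

Cover $\mathcal C$ by finitely many closed sets of small diameter. The projection of one of them, $\mathcal C'$, contains a coordinate ball $B$, with center $y_*$. There is a smooth trivialization $\Phi_*$ of $F$ over $B$ such that $\Phi_*^{-1}\Phi(0)$ is close to the identity for all $(\phi,\Phi)\in\mathcal C'$ lying over $B$.

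For large $m$, the continuous function
$$y\mapsto\langle\xi_i,\Phi_*^{-1}\sigma(y)\rangle-m|y-y_*|^2$$
has a local maximum at a point $y_i$ in the interior of $B$. In a chart $c\in\mathcal C'$ at $y_i$, this says that $\langle\xi_i(v),\sigma_c(v)\rangle\le q_i(v)$ near $0$, with equality at $0$. Here $q_i$ and $\xi_i(\cdot)$ are smooth, and $\xi_i':=\xi_i(0)$ is close to $\xi_i$. Using (5), we obtain linear forms $\ell_i$ with
$$\langle\xi_i',f(v)\rangle\le\ell_i(v)+C|v|\,|f(v)|+C|v|^2. \tag{6}$$

If the cover is fine enough, the convex hull of the $\xi'_i$ still contains $0$ in its interior. Hence $|f|\le C\max_i\langle\xi'_i,f\rangle$, and (6) gives $f(v)=O(|v|)$. Substituting this back into (6) gives
$$g_i:=\langle\xi'_i,f\rangle-\ell_i\le C|v|^2.$$

Choose $s_i>0$ with $\sum s_i\xi'_i=0$. The linear form $-\sum s_i\ell_i=\sum s_ig_i$ is at most $C|v|^2$, so it vanishes. Therefore each $g_i$ is also bounded below by $-C|v|^2$. Since the $\xi'_i$ span $U^*$, the lemma follows. ∎

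### 6.3. Proof of Theorem 6.1

We work in local coordinates. By (5) and Lemma 6.3, there are uniformly bounded linear maps $D_y^\lambda$ on $E_y^\lambda$ with the following property. For every $y$ and every small $w\in E^\lambda_y$, there is a point $y'$ with
$$y'=y+w+O(|w|^2),\qquad \sigma(y')=\sigma(y)+D^\lambda_yw+O(|w|^2).$$
All constants are uniform.

Given $z$ near $y$, decompose $z-y$ by weights and make one such move for each weight. Since the splitting is continuous, this at least halves the distance to $z$. It changes $\sigma$ by $O(|z-y|)$. Iterating shows that $\sigma$ is Lipschitz. Consequently
$$\sigma(y+w)=\sigma(y)+D_y^\lambda w+O(|w|^2)\qquad(w\in E_y^\lambda).$$

Now let $\rho=|y-z|$. Take unit vectors $w\in E_y^\lambda$ and $w'\in E_z^\lambda$ with $|w-w'|\le C\rho^{\theta'}$, where $\theta'$ is a Hölder exponent of $E^\lambda$. Comparing difference quotients with step $\sqrt\rho$ gives
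$$|D^\lambda_yw-D^\lambda_zw'|\le C(\rho^{1/2}+\rho^{\theta'}).$$
Thus $\bigoplus_\lambda D^\lambda$ is Hölder. By Rademacher's theorem it is the derivative of $\sigma$ almost everywhere. A Lipschitz map whose derivative agrees almost everywhere with a continuous function is $C^1$, with that derivative. ∎

Applying the theorem to the weight projections in $\operatorname{End}F$ gives:

**Corollary 6.4.** *The weight spaces of every smooth graded bundle are smooth. In particular all $E^\lambda$ are smooth.*

## 7. Algebraic preparatory step I: the group of Lyapunov paths

### 7.1. Lyapunov flows on the frame bundle

Let $\mathcal P$ be the bundle of grading preserving isomorphisms $p:V\to T_xM$. It is a smooth principal bundle with group $L=\prod GL(V^\lambda)$. We write $R_l$ for the action of $l\in L$, and $a_*$ for the action of $Da$. Put $\|p\|=\max(|p|,|p^{-1}|)$.

The smooth $A$-bundle $\mathrm{At}=T\mathcal P/L$ is an extension of $TM$ by $\bigoplus\operatorname{End}E^\lambda$, which has weight zero. So it is graded, and $\mathrm{At}^\lambda\to E^\lambda$ is an isomorphism for $\lambda\ne0$. The inverse maps form a smooth invariant partial connection along $\bigoplus_{\lambda\ne0}E^\lambda$.

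Parallel transport along a curve in a leaf of $W^\chi$ is equivariant, and differs from $I$ by $O(\text{length})$ on short curves. By (2), it equals $h$.

For $v\in\bigoplus_{\lambda\ne0}V^\lambda$, let $X_v(p)$ be the horizontal lift of $p(v)$. These vector fields are smooth and $A$-invariant, and $(R_l)_*X_v=X_{l^{-1}v}$. Let $V^{[\chi]}\subset V$ correspond to $E^{[\chi]}$. We call the flows of $X_v$, for $v\in V^{[\chi]}$, the *Lyapunov flows*.

**Lemma 7.1.** *Lyapunov flows are complete, and*
$$\|\exp(X_v)p\|\le C_\epsilon(1+|v|)^\epsilon\,\|p\|^{1+\epsilon}\qquad(v\in V^{[\chi]}).$$

*Proof.* An integral curve projects to a curve in a leaf with parallel velocity. This is a smooth differential equation on the total space of $E^{[\chi]}$. For uniformly small initial velocity, the solution exists for time one and has length at most one.

The initial velocity $p(v)$ is made that small by $a^n$, where $\chi(a)<0$ and $n=O(\log(2+|p(v)|))$. By invariance, the original solution exists for time one and has length at most $e^{Cn}$. Now apply Lemma 5.2(4). ∎

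### 7.2. Tensorial vector fields

Let $T$ be a finite direct sum of tensor products of copies of $V$ and $V^*$. Let $\tau$ be an $L$-equivariant linear map from $T$ to the smooth $A$-invariant vector fields on $\mathcal P$. We call the fields $\tau(w)$ *tensorial*.

The fields $X_v$, the generators of $L$ and the generators of $A^\circ$ are tensorial. Sums and brackets of tensorial fields are tensorial, as one sees by taking direct sums and tensor products of the spaces $T$.

**Lemma 7.2.** *If a tensorial field vanishes at $p$, then it vanishes at every transport of $p$ along a Lyapunov path. If $w$ has weight $\gamma$, then $\tau(w)$ takes values in $\mathrm{At}^\gamma$.*

*Proof.* The formula $[p,w]\mapsto\tau(w)(p)$ defines a smooth equivariant map of graded bundles $\mathcal P\times_LT\to\mathrm{At}$. It preserves weights, and commutes with holonomy by Lemma 5.2(3). ∎

Fix $p_0\in\mathcal P$, and let $P$ be the set of its transports along Lyapunov paths. Along a leaf of $W^\chi$, the fields $X_v$ with $v\in V^{[\chi]}$ frame any parallel section. So $P$ is also the orbit of $p_0$ under the Lyapunov flows. Put
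$$Q=\overline P,\qquad K=\overline{\{l\in L:\ p_0l\in P\}}.$$
Thus $K$ is the closure of the holonomy group of Lyapunov cycles. Let $\mathfrak k$ be its Lie algebra.

**Proposition 7.3.** *The set $Q$ is a connected smooth principal $K$-subbundle of $\mathcal P$. The restrictions to $Q$ of the tensorial fields tangent to $Q$ form a Lie algebra $\mathfrak g$, and evaluation $\mathfrak g\to T_pQ$ is bijective for every $p\in Q$. Moreover $\mathfrak g=\mathfrak g'+\mathfrak k$, where the subalgebra $\mathfrak g'$ generated by the $X_v$ is an ideal.*

*Proof.* Consider the countably many maps
$$(t_1,\dots,t_m)\mapsto\exp(t_1X_{v_1})\cdots\exp(t_mX_{v_m})p_0, \tag{7}$$
with the $v_i$ taken from a fixed homogeneous basis. Their projections cover $M$. By Sard's theorem one of these projections is a submersion somewhere, so $P$ contains a smooth local section.

Every Lyapunov path is realized by a composition of flows of smooth vector fields on $M$ tangent to the bundles $E^{[\chi]}$. Their horizontal lifts preserve $P$, and move the local section to a neighborhood of any given point. Hence $Q=PK$ is a smooth principal $K$-subbundle. It is connected because $P$ is.

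By Lemma 7.2 and density of $P$, evaluation on $\mathfrak g$ is injective at points of $P$. Since $K$ preserves $\mathfrak g$, it is injective at all points of $Q$. In particular $\dim\mathfrak g\le\dim Q$.

We now use Palais's theorem [P, Chapter IV]: a finite-dimensional Lie algebra of vector fields that is generated by complete fields integrates to a Lie group action. So $\mathfrak g'$ integrates to an action of a simply connected group $G'$, with orbit $P$. The maps (7) factor through this orbit. Thus at some point the values of $\mathfrak g'$ project onto $TM$, and those of $\mathfrak g'+\mathfrak k$ span $TQ$.

It follows that $\mathfrak g=\mathfrak g'+\mathfrak k$ and $\dim\mathfrak g=\dim Q$. Since $K$ permutes the $X_v$, it normalizes $\mathfrak g'$. ∎

By Palais's theorem again, $\mathfrak g$ generates a connected Lie group $G$ of diffeomorphisms of $Q$. It acts transitively, with discrete stabilizer $\Gamma$. So $Q=G/\Gamma$ and $M=Q/K$. We do not yet know that $K$ is compact, or that $\Gamma$ is a lattice.

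### 7.3. The structure of $\mathfrak g'$

**Proposition 7.4.** *The algebra $\mathfrak g'$ is perfect. It has a Levi subalgebra $\mathfrak s$ in which every simple factor has real rank at least two and contains a nonzero $X_v$ with $v$ homogeneous.*

*Proof.* By Lemma 7.2, giving $X_v$ the weight of $v$ defines a grading of $\mathfrak g'$. An element of weight $\lambda\ne0$ agrees with some $X_v$ at $p_0$, and hence equals it.

Fix $\chi\in\Delta$. The $X_v$ with weights outside $\mathbb R\chi$ generate a graded subalgebra. By $(*)$ and the argument with (7), its values at some point project onto $TM$. Being graded, it contains every $X_v$, so it equals $\mathfrak g'$. Therefore *a graded quotient of $\mathfrak g'$ whose weights lie on one line is zero*.

Applying this to the weight spaces of the abelianization shows that $\mathfrak g'$ is perfect.

A fully reducible group of automorphisms preserves some Levi subalgebra [Mo], so we can choose $\mathfrak s$ graded. Each simple factor of $\mathfrak s$ is a graded quotient of $\mathfrak g'$, and thus has two independent weights. Its grading is given by commuting real diagonalizable derivations, which are inner. So its real rank is at least two. ∎

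## 8. Algebraic preparatory step II: compactness of the cycle holonomy

The framing $\mathfrak g$ defines a smooth measure $\mu$ on $Q$. The groups $G$ and $K$ multiply $\mu$ by characters. Since $\mathfrak g'$ is perfect, $G'$ preserves $\mu$.

Put $Q_R=\{p\in Q:\|p\|\le R\}$. We claim that
$$\mu(Q_R)\le CR^C\qquad(R\ge1). \tag{8}$$
Indeed, $Q_R$ is covered by $CR^C$ translates of a fixed compact set, by elements $l\in K$ with $|l^{\pm1}|\le CR$. This follows from polynomial volume growth of norm balls in $L$. Each such $l$ multiplies $\mu$ by at most $CR^C$, because the $K$-module $\mathfrak g$ is a subquotient of a tensor representation.

Let $S$ be the simply connected group with Lie algebra $\mathfrak s$. It acts on $Q$ through $G'$.

**Lemma 8.1.** *For compact sets $\Omega\subset S$ and $Q_*\subset Q$, the set $\Omega^nQ_*$ has measure at most $e^{o(n)}$.*

*Proof.* Let $S=K_SA_SN_S$ be an Iwasawa decomposition, and let $Z$ be the center of $S$. It is a finitely generated group, cocompact in $K_S$.

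The action of $S$ on $S/A_SN_S\cong K_S$ commutes with $Z$, so $\Omega$ moves points a bounded distance. Hence every $g\in\Omega^n$ can be written $g=z\,g_1\,a\,u$. Here $z$ lies in a set $Z_n\subset Z$ of cardinality polynomial in $n$, the element $g_1$ lies in a fixed compact set, and $a\in A_S$, $u\in N_S$.

Since $\|\operatorname{Ad}(au)^{\pm1}\|\le e^{Cn}$, we can conjugate $u$ into a fixed compact set by an element of $A_S$ with logarithm $O(n)$. This gives
$$g=z\,g_1\,a_1\,g_2\,a_2,$$
with $g_1,g_2$ in a fixed compact set, $a_i\in A_S$ and $|\log a_i|\le Cn$.

We claim that $z^{-1}g$ acts as a product of a bounded number of Lyapunov flow maps $\exp X_v$, with $|v|\le e^{Cn}$. For elements of a fixed compact set this follows from Baire's theorem, because the Lyapunov flows generate $G'$.

For the factors in $A_S$, take in each simple factor an element $X=X_v$ as in Proposition 7.4. It is nilpotent, so it belongs to an $\mathfrak{sl}_2$-triple $(X,H_0,Y)$, in which $Y$ is conjugate to $-X$. We have
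$$\exp(tH_0)=w(e^t)w(1)^{-1},\qquad w(s)=\exp(sX)\exp(-s^{-1}Y)\exp(sX).$$
This identity holds in $SL(2,\mathbb R)$, and lifts to its universal cover by continuity in $t$. Finitely many fixed conjugates of the elements $H_0$ form a basis of $\operatorname{Lie}(A_S)$. The claim follows.

Applying Lemma 7.1 a bounded number of times gives $\Omega^nQ_*\subset Z_nQ_{R_n}$ with $\log R_n=o(n)$. Since $Z$ preserves $\mu$, the lemma follows from (8). ∎

**Proposition 8.2.** *The group $K$ is compact.*

*Proof.* A connected semisimple group whose simple factors all have real rank at least two has property (T), whatever its center [BHV, §3.5].

Suppose that the representation $\pi$ of $S$ on $L^2(Q,\mu)$ has no nonzero invariant vector. Then $\|\pi(\nu)\|<1$ for some compactly supported probability measure $\nu$ on $S$. Let $f$ be the indicator function of a compact set of positive measure. The functions $\pi(\nu)^nf$ all have the same positive integral. By Lemma 8.1 their supports have measure at most $e^{o(n)}$. The Cauchy–Schwarz inequality gives $\|\pi(\nu)^nf\|_2\ge e^{-o(n)}$, a contradiction.

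So there is a nonzero $S$-invariant $f\in L^2(Q,\mu)$. By Mautner's lemma, the Lie algebra of its stabilizer in $G'$ contains every vector contracted by an element of $\operatorname{Ad}S$. This algebra is $\mathfrak s$-invariant, and $\mathfrak s$ has no compact factor. It therefore contains every nontrivial irreducible $\mathfrak s$-submodule of $\mathfrak g'$.

These submodules generate a subalgebra that is normalized by the centralizer of $\mathfrak s$. That subalgebra is thus an ideal containing $\mathfrak s$. It equals $\mathfrak g'$, since $\mathfrak g'$ is perfect. Hence $f$ is $G'$-invariant.

The image of $G'$ is normal in $G$. Its orbits are the sets $Pl$ with $l\in K$, and these are dense in $Q$. The convolution of $f$ with any function in $C_c(G)$ is continuous and $G'$-invariant, hence constant. So $f$ is constant, and $\mu(Q)<\infty$.

It follows that $K$ preserves $\mu$. A group that acts properly and preserves a finite measure of full support is compact. ∎

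## 9. Proof of Theorems 3.1 and 3.2

### 9.1. Abelian actions

By Proposition 8.2, $Q=G/\Gamma$ is compact, so $\Gamma$ is a cocompact lattice. The group $K$ acts freely on $Q$, with quotient $M$. It preserves $\mathfrak g$, so it acts by affine maps. Also $K^\circ\subset G$, because $\mathfrak k\subset\mathfrak g$.

For $a\in A$, the map $a_*$ preserves every $X_v$. It therefore sends $P$ to another orbit of the Lyapunov flows. Since $P$ meets every fiber, this orbit is $Pz(a)$ for some $z(a)\in L$. Thus $a_*Q=Qz(a)$. As $a_*$ commutes with $L$, the element $z(a)$ normalizes $K$. The map
$$\hat a=R_{z(a)}^{-1}\circ a_*$$
preserves $Q$ and $\mathfrak g$, normalizes $K$, and covers $\alpha(a)$. This proves (1) of the theorem.

On $A^\circ$, the map $a\mapsto z(a)K$ is a smooth homomorphism into $N_L(K)/K$. By averaging over $K$, its derivative lifts to a linear map $\zeta$ into the Lie algebra of the centralizer of $K$.

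A commutator $[\zeta(a),\zeta(a')]$ lies in $\mathfrak k$, so it is a semisimple matrix. It commutes with $\zeta(a)$, so it is nilpotent by Jacobson's lemma. Hence it is zero.

We may therefore take $z(a)=\exp\zeta(a)$. Then $a\mapsto\hat a$ is an action of $A^\circ$ on $Q$ that commutes with $K$. Its generators are tensorial, so it takes values in $G$. This proves (2). ∎

### 9.2. Semisimple actions

Let $A$ be the split Cartan subgroup of $H$. We first verify $(*)$, using Weyl elements as in [VW] and [DSVX]. The rank assumption implies that the Weyl group preserves no line.

Suppose that $\Delta$ lay on one line $\mathbb R\chi$. The proof of Lemma 2.2 would give $\omega_{TM}=0$ on $\ker\chi$. By Weyl invariance and subadditivity, $\omega_{TM}$ would vanish everywhere, which is impossible. So $E^0$ has subexponential growth, and the coarse Lyapunov foliations are characterized by exponential contraction.

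This has two consequences. First, the normalizer of $A$ permutes the foliations according to the Weyl group. Second, if $Y$ lies in the root space of $\beta$, then each nontrivial orbit of $\exp(tY)$ lies in a coarse Lyapunov leaf whose form is a positive multiple of $\beta$.

By accessibility and Section 2.2, any two points are joined by a Lyapunov path. Fix $\chi\in\Delta$. Since $\mathbb R\chi$ is not Weyl invariant, some root $\beta$ is neither proportional nor orthogonal to $\chi$. Its reflection moves the line $\mathbb R\chi$. It is represented by a product $w$ of three root elements for $\pm\beta$.

A leg $(x,y)$ whose form lies in $\mathbb R\chi$ can now be replaced by the path
$$x\rightsquigarrow wx\to wy\rightsquigarrow y,$$
which avoids $\chi$. This proves $(*)$, and Theorem 3.1 applies to $A$.

It remains to lift $H$. Let $Y$ be a root vector for $\beta$, regarded as a vector field on $M$. It satisfies $Da\,Y=e^{\beta(a)}Y\circ a$. So it is an invariant section of the graded bundle obtained by twisting $TM$ with the character $e^{-\beta}$. Hence it takes values in $E^\beta$ and is parallel.

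Thus $v=p^{-1}Y$ is constant on $P$, and therefore on $Q$. It follows that $K$ fixes $v$, and that $X_v\in\mathfrak g$ is a $K$-invariant lift of $Y$.

Let $\mathfrak c\subset\mathfrak g$ consist of the $K$-invariant fields that project to generators of the $H$-action. Root vectors generate $\operatorname{Lie}(H)$, so $\mathfrak c$ maps onto the algebra of all these generators. The kernel lies in $\mathfrak k$ and is central in $\mathfrak c$.

A central extension of a semisimple Lie algebra splits. Integrating a splitting gives a homomorphism $\widetilde H\to G$ whose image commutes with $K$ and which induces the given action on $M$. ∎
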